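\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\hh}{\mathbb H^2}
\newcommand{\hr}{\mathbb H^2\times\mathbb R}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\nn}{\mathbf n}
\newcommand{\psl}{\widetilde{\rm PSL}_2(\mathbb R,\tau)}

\title{Embedded surfaces with finite total curvature and prescribed conformal type in $\hr$ and $\widetilde{\rm PSL}_2(\rr)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every compact Riemann surface with a finite, nonempty set of punctures admits a proper conformal embedding in $\E(\kappa,\tau)$ with constant mean curvature $H$ and finite total curvature, whenever $4H^2+\kappa<0$. This covers minimal surfaces in $\psl$ for every $\tau$, and surfaces with $0\le H<1/2$ in $\hr$. In particular there are embedded examples with one end and any genus. The surfaces are obtained by gluing copies of a single Scherk graph over an ideal quadrilateral.
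\end{abstract}

\section{Introduction}

The first non-flat complete minimal surfaces with finite total curvature in $\hr$ were the Scherk graphs over ideal polygons of Collin and Rosenberg \cite{CR}. The asymptotic behavior of this class is now well understood. By work of Hauswirth and Rosenberg \cite{HR}, of Hauswirth, Nelli, Sa Earp and Toubiana \cite{HNST}, and of Hauswirth, Menezes and Rodr\'\i guez \cite{HMR}, it consists exactly of the proper minimal surfaces of finite topology whose ends are asymptotic to \emph{admissible polygons at infinity}. Such a polygon is a closed curve made of finitely many complete geodesics, placed alternately at heights $+\infty$ and $-\infty$ and joined by ideal vertical lines. It is also shown in \cite{HMR} that these conditions imply finite total curvature in $\psl$.

Less is known about existence. In $\hr$ there are the horizontal catenoids and $k$-noids \cite{MoR,P}, the twisted Scherk disks \cite{PR}, the $k$-noids of genus one with $k\ge3$ \cite{CM}, and the surfaces of Mart\'\i n, Mazzeo and Rodr\'\i guez \cite{MMR}, which have any genus and many ends. It is asked in \cite{HMR} whether there are examples with one end and genus one or higher, and Coskunuzer \cite{Co} asks which finite topologies occur for embedded examples. In the recent account \cite{CIR}, examples of positive genus with one or two ends are still only expected.

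The same questions make sense in the spaces $\E(\kappa,\tau)$, $\kappa<0$, which are $\hr$ for $\tau=0$ and $\psl$ for $\tau\ne0$, and for surfaces of constant \emph{subcritical} mean curvature, that is, $4H^2+\kappa<0$. When $(H,\tau)\neq(0,0)$ the projection to $\hh$ is no longer harmonic, and when $\tau\ne0$ there are no reflections in planes. In this range one has ideal Scherk graphs \cite{FM,Me,MN}. For $\tau=0$ there are also symmetric examples of genus zero and one \cite{CMR,CS}, which are not always embedded and whose total curvature was expected to be finite.

We solve the existence problem in the whole subcritical range, and we prescribe the conformal structure as well as the topology. Finite total curvature means $\int|K|<\infty$, where $K$ is the Gauss curvature.

\begin{theorem}\label{th:main}
Let $4H^2+\kappa<0$ and $\tau\in\rr$. Let $X$ be a compact connected Riemann surface minus a finite nonempty set. Then $X$ admits a proper conformal embedding in $\E(\kappa,\tau)$ with constant mean curvature $H$ and finite total curvature. Its second fundamental form is bounded by a constant depending only on $\kappa,\tau,H$. If $H=0$, its ends are asymptotic to pairwise disjoint embedded admissible polygons at infinity.
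\end{theorem}

\begin{corollary}
For all $g\ge0$ and $k\ge1$ there are properly embedded surfaces of genus $g$, with $k$ ends and finite total curvature, which are minimal in any given $\psl$, or which have any given constant mean curvature $H\in[0,1/2)$ in $\hr$.
\end{corollary}

For $H=\tau=0$ this answers the two questions quoted above. Some restriction on $H$ is necessary: for $H>1/2$ there is no properly embedded $H$-surface in $\hr$ with finite topology and one end \cite{EGR}.

Let us describe the proof. A Scherk graph over an ideal quadrilateral looks like two vertical cylinders far below, and like two other cylinders far above. We regard it as a \emph{flip} between two ways of joining four ideal points in pairs. We stack many such graphs at very different heights, following a sequence of flips of a system of disjoint arcs. Each graph contributes one obstruction to correcting the mean curvature, and we remove it by moving one ideal vertex (Theorem~\ref{th:glue}). At large scale the resulting surface looks like a union of Euclidean half-planes. By adding many small flips we make this flat surface conformally close to any given one, and a fixed point argument reaches $X$ exactly.

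Several ideas come from earlier work. Gluing along vertical planes, using that their Jacobi operator is $\Delta-1$, is due to \cite{MMR}. Enlarging Scherk graphs by quadrilaterals goes back to \cite{CR}, and horizontal catenoids are known to degenerate into two Scherk graphs (see \cite{CIR}). Removing obstructions by moving the pieces is in the spirit of Kapouleas \cite{Ka}. Our flat surfaces are half-plane surfaces in the sense of Gupta \cite{Gu}. The use of many small additions to control the conformal structure is inspired by Bishop \cite{Bi}, and the fixed point argument in Teichm\"uller space goes back to Garsia \cite{Ga}.

\medskip
\noindent{\bf Open problems}. We do not prescribe the polygons at infinity, and we make no attempt to minimize their number of sides. What is the least total absolute curvature of an embedded example of given topology, and does it depend on $(H,\tau)$? Which conformal types occur when $4H^2+\kappa=0$?

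\section{Preliminaries}

After scaling and choosing the normal we assume $\kappa=-1$ and $0\le H<1/2$, and we set $c=\sqrt{1-4H^2}$. The space $\E=\E(-1,\tau)$ is $\{|z|<1\}\times\rr$ with the metric
\[
ds^2=\lambda^2|dz|^2+\big(dt-2\tau\lambda\,{\rm Im}(\bar z\,dz)\big)^2,\qquad \lambda=\frac2{1-|z|^2}.
\]
The projection $\pi:\E\to\hh$ is a Riemannian submersion and $\xi=\partial_t$ is a unit Killing field. The form $dt$ is bounded, together with all its covariant derivatives. Every isometry of $\hh$ lifts to an isometry of $\E$. The lift preserves $\xi$ if the isometry is direct, and reverses $\xi$ otherwise.

For a surface with unit normal $\nn$ and shape operator $A$ we write $\nu=\langle\nn,\xi\rangle$ and
\[
J=\Delta+V,\qquad V=|A|^2+{\rm Ric}(\nn).
\]
A normal variation $u\nn$ changes twice the mean curvature by $Ju$, to first order. On an $H$-surface, $J\nu=0$. A complete surface has \emph{bounded geometry} if $A$ and all its covariant derivatives are bounded. For an $H$-surface it suffices that $A$ is bounded.

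An \emph{arc} is a complete oriented curve in $\hh$ with geodesic curvature $2H$ with respect to its left normal. Given distinct ideal points $a,b$, there is exactly one arc $ab$ with \emph{source} $a$ and \emph{sink} $b$. Two arcs with the same source, or the same sink, are asymptotic there: in a half-plane model with that point at $\infty$ they are parallel Euclidean rays. The cylinder $C_\gamma=\pi^{-1}(\gamma)$ over an arc is a flat $H$-surface, with Jacobi operator $\Delta-c^2$. On the cylinder over any curve we use \emph{flat coordinates} $(x,y)$, where $x$ is the arclength of the curve and $y$ is the height above a horizontal lift.

\subsection{Surfaces which become vertical at infinity}

\begin{lemma}\label{lem:decay}
Let $M$ be a connected $H$-surface with bounded geometry such that $\nu\to0$ at infinity. Then every bounded solution of $Ju=0$ satisfies $|u|+|\nabla u|\in L^1\cap L^2$, and $M$ has finite total curvature.
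\end{lemma}

\begin{proof}
By interpolation $\nabla\nu\to0$. Let $T$ be the tangent part of $\xi$ and $T^\perp$ its rotation by a right angle. The structure equations \cite{D} give
\[
AT=-\nabla\nu\pm\tau T^\perp,\quad K=\det A+\tau^2-(1+4\tau^2)\nu^2,\quad {\rm Ric}(\nn)=-1-2\tau^2+(1+4\tau^2)\nu^2 .
\]
Near infinity, in the frame $(T,T^\perp)/|T|$, we thus have $A=\left(\begin{smallmatrix}0&\pm\tau\\ \pm\tau&2H\end{smallmatrix}\right)+O(|\nabla\nu|)$. Hence
\begin{equation}\label{eq:K}
|K|+|V+c^2|=O(|\nabla\nu|+\nu^2).
\end{equation}
In particular $K\to0$, so the area of intrinsic balls grows subexponentially, by comparison.

Fix a small $r_0>0$. Outside a compact set $V\le-c^2/2$. There, for a uniform $\epsilon>0$, the function $1-\epsilon(r_0^2-{\rm dist}(q,\cdot)^2)$ is a positive supersolution of $J$ on $B(q,r_0)$. The maximum principle gives $|u(q)|\le(1-\epsilon r_0^2)\sup_{B(q,r_0)}|u|$. By iteration $u$ decays exponentially, and so does $\nabla u$ by interior estimates. This proves the first assertion. The second follows by taking $u=\nu$ in \eqref{eq:K}.
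\end{proof}

\subsection{The Scherk graph $S$}

An \emph{ideal Scherk graph} is a complete $H$-graph over a domain with $2n$ ideal vertices, whose sides have curvature $2H$ and $-2H$ alternately with respect to the inner normal, and whose boundary values on these sides are $+\infty$ and $-\infty$ respectively. Minimal ones over an ideal square exist in every $\E(\kappa,\tau)$ with $\kappa<0$ \cite{CR,Me}. Manzano and Nelli \cite{MN} proved that the domain of an ideal Scherk graph has area $2\pi(n-1)/(-\kappa-4H^2)$, and that Daniel's sister correspondence takes ideal Scherk graphs to ideal Scherk graphs. The correspondence preserves $\kappa+4H^2$ and the area $\int\nu$ of the domain, hence it preserves $n$. We apply it to the minimal graph over a square in $\E(4H^2-1,\sqrt{H^2+\tau^2})$, as is done for $\tau=0$ in \cite{HMR2}.

We obtain a complete $H$-graph $S=\{t=f\}\subset\E$, with $\nu>0$, over a quadrilateral $\Omega$ whose vertices, in counterclockwise order, we call $a,b,a',b'$. The function $f$ tends to $+\infty$ on the arcs $ab$, $a'b'$, and to $-\infty$ on the arcs $ab'$, $a'b$. The reflection of $\hh$ which exchanges $a$ with $b$ and $a'$ with $b'$ preserves $\Omega$. Its lift takes $S$ to an $H$-graph $S^-$ over $\Omega$ with the opposite boundary values.

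A \emph{Scherk quadrilateral} is the image of $\Omega$, with its oriented sides, by a direct isometry. A \emph{block} is the image of $S$ or $S^-$ by a lift of such an isometry. The next two lemmas hold for all blocks.

\begin{lemma}\label{lem:S}
The graph $S$ has bounded geometry and an embedded tubular neighborhood of positive radius, and $\nu\to0$ at infinity. Moreover:
\begin{enumerate}
\item The bounded solutions of $Ju=0$ on $S$ are the multiples of $\nu$.
\item Let $\gamma$ be a side where $f=\pm\infty$. For small $\epsilon$, the part of $S$ within distance $\epsilon$ of $C_\gamma$ is the normal graph of one function $v_\gamma$ over a domain of $C_\gamma$, with matching orientations. This domain contains all points where $\pm t$ is large, and all points projecting near an endpoint of $\gamma$. The function $v_\gamma$ tends to zero uniformly, with all derivatives, as $t\to\pm\infty$ or as the projection tends to an endpoint.
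\end{enumerate}
\end{lemma}

\begin{proof}
Since $S$ is complete and stable, $A$ is bounded \cite{RST}. The function $\nu$ is positive and Lipschitz, and $\int_S\nu={\rm Area}(\Omega)<\infty$. So $\nu\to0$, and Lemma~\ref{lem:decay} applies. If $u$ is a bounded Jacobi field, then ${\rm div}(\nu^2\nabla(u/\nu))=0$, whence
\[
\int\eta^2\nu^2|\nabla(u/\nu)|^2\le4\int u^2|\nabla\eta|^2
\]
for every cutoff function $\eta$. As $u\in L^2$, item 1 follows.

Consider points of $S$ whose distance to $C_\gamma$ tends to zero. They diverge in $S$. After applying isometries, neighborhoods of these points subconverge to a surface with $\nu=0$. It projects into the limit of $\partial\Omega$, because $\Omega$ is thin at its vertices, and near our points this limit is the limit of $\gamma$. Hence, for small $\epsilon$, the surface $S$ is almost orthogonal to the normal geodesics of $C_\gamma$ within distance $\epsilon$.

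Suppose $f=+\infty$ on $\gamma$; the other case is symmetric. The $\epsilon$-neighborhood of $\gamma$ in $\Omega$ is foliated by normal segments starting on $\gamma$. The normal geodesics of $C_\gamma$ are their horizontal lifts, at all heights. By transversality $f\circ\pi-t$ is strictly decreasing along each lift, starting from $+\infty$. A segment either ends on an adjacent side, where $f=-\infty$, or ends at distance $\epsilon$ from $\gamma$. The first case occurs near the vertices, and $f$ is bounded above on the set of endpoints of the second kind. So each normal geodesic meets $S$ at most once within distance $\epsilon$, and exactly once if it is high or near a vertex. The distance to the intersection tends to zero in both cases, and the derivatives tend to zero by interpolation. This proves item 2. The tubular neighborhood exists because the rest of $S$ is compact.
\end{proof}

We now compute the effect of moving a vertex $p$ of $\Omega$. Take a half-plane coordinate $w$ with $p=\infty$, and a Killing field $Z$ of $\E$ lifting $w^2\partial_w$. Let $\chi$ be a smooth function on the closed disk, equal to $1$ near $p$ and to $0$ near the other vertices. We call $W=(\chi\circ\pi)Z$ a \emph{bending field} at $p$. It commutes with $\xi$. Let $h=J\langle W,\nn\rangle$ be the derivative of twice the mean curvature of $S$ along its flow. The function $h$ is bounded, and it vanishes over neighborhoods of the four vertices, where $W$ is Killing.

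\begin{lemma}\label{lem:flux}
$\int_S\nu h\ne0$.
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the flow of $W$ and $\varphi_s$ its projection. Let $D$ be the complement in $\hh$ of four small horodisks at the vertices, and set $U=S\cap\pi^{-1}(D)\cap\{|t|\le t_0\}$ and $U_s=\Phi_s(U)$. Since $\xi$ is Killing, the divergence theorem gives
\[
\int_{U_s}2(H_s-H)\nu_s=\int_{\partial U_s}\langle\xi,\eta_s\rangle-2H\,{\rm Area}(\varphi_s(\pi U)),
\]
where $\eta_s$ is the outer conormal. We differentiate at $s=0$. The boundary curves over the horocycles contribute nothing, since there $\Phi_s$ is an isometry preserving $\xi$. As $t_0\to\infty$ the other boundary curves converge, after vertical translation, to cross-sections of the four cylinders. On any vertical cylinder the flux of $\xi$ across a cross-section is the length of its projection. If $\alpha$ and $\beta$ are the unions of the sides where $f=+\infty$ and $f=-\infty$, we get
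\[
\int_S\nu h=\frac d{ds}\Big|_{s=0}\Big(|\varphi_s(\alpha\cap D)|-|\varphi_s(\beta\cap D)|-2H\,{\rm Area}(\varphi_s(\Omega\cap D))\Big).
\]
In this first variation the integrals along the sides cancel, because the sides are arcs. Only the terms at the horocycle of $p$ remain.

The sides of $\alpha$ and $\beta$ at $p$ are rays $x_++re$ and $x_-+re$, $r>0$, where $x_+\ne x_-$ are real, $e=e_1+ic$, and $e_1|x_+-x_-|=2H(x_+-x_-)$. At the horocycle ${\rm Im}\,w=rc$, each endpoint term is
\[
\frac{{\rm Re}(w^2\bar e)}{{\rm Im}\,w}=\frac{re_1+2x_\pm}{c}+O(1/r).
\]
The flux of $w^2\partial_w$ across the horocyclic segment is $2e_1|x_+-x_-|/c+O(1/r)$. Letting $r\to\infty$,
\[
\int_S\nu h=\frac2c\,(1-4H^2)(x_+-x_-)=2c\,(x_+-x_-)\ne0. \qedhere
\]
\end{proof}

\subsection{Configurations and their flat models}\label{sec:conf}

Fix $2n$ distinct ideal points, called \emph{vertices}, of which $n$ are sources and $n$ are sinks. A \emph{matching} is a set of $n$ pairwise disjoint arcs from the sources to the sinks, using each vertex once.

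\begin{definition}
A \emph{configuration} is a sequence of matchings $\mu_0,\dots,\mu_N$ in which $\mu_j$ is obtained from $\mu_{j-1}$ by a \emph{flip}: two opposite sides of a Scherk quadrilateral $\Omega_j$ are replaced by the other two. It is \emph{regular} if the quadrilaterals can be ordered, not necessarily by their index, so that each $\Omega_j$ has a vertex $p_j$ which is not a vertex of any earlier one.
\end{definition}

The other arcs of $\mu_j$ miss $\partial\Omega_j$ and have different endpoints, so they are at positive distance from $\Omega_j$.

Choose heights $t_1<\dots<t_N$, and put $t_0=-\infty$, $t_{N+1}=+\infty$. For each vertex $p$ take a Euclidean half-plane $\Pi_p$, equal to $\{x\le0\}$ for a source and to $\{x\ge0\}$ for a sink. If $p,q$ are joined by an arc of $\mu_j$, identify the points $(0,y)$ of $\Pi_p$ and $\Pi_q$ for $t_j\le y\le t_{j+1}$. The result is the \emph{flat model} $Y$. It is an oriented flat surface with a cone point of angle $4\pi$ for each flip. Its Euler characteristic is $n-N$, and its ends correspond to the closed curves formed alternately by arcs of $\mu_0$ and $\mu_N$. Unless otherwise stated, $t_j=j$.

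\medskip
\noindent{\bf Rows}. In the half-plane model take a Scherk quadrilateral with vertices $\infty,0,\vartheta,1$, where $0<\vartheta<1$; the vertex $0$ can be chosen to be a source or a sink. Let $\Omega_j$ be its translate by $j-1$, for $1\le j\le m$. Let $\mu_j$ consist of the ray between $\infty$ and $j$, the short sides between $i-1$ and $i-1+\vartheta$ for $1\le i\le j$, and the short sides between $i-1+\vartheta$ and $i$ for $j<i\le m$. Each $\Omega_i$ lies in the strip between the parallel rays at $i-1$ and $i$. So the arcs of $\mu_j$ have disjoint closures in the closed half-plane, and we have a configuration. We call it a \emph{row}. It is regular, with $p_j=j-1+\vartheta$.

\begin{definition}
A \emph{decoration} $T$ of a configuration is a finite set $T_p\subset\rr$ for each vertex $p$. The surface $Y_T$ is obtained from $Y$ by slitting each $\Pi_p$ along the horizontal rays at the heights in $T_p$, and inserting in each slit a flat sector of angle $2\pi$.
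\end{definition}

The modified $\Pi_p$ is exactly the flat model of a row with heights $T_p$, with the half-plane $\Pi_\infty$ removed. So $Y_T$ is again a union of half-planes. They correspond to the \emph{final vertices}: the vertices $p$ with $T_p$ empty, and the vertices of the rows other than $\infty$. A decoration does not change the topology, and $Y_T$ defines a point $[Y_T]$ in the Teichm\"uller space of the punctured surface $Y$.

\section{Gluing}

\begin{theorem}\label{th:glue}
Consider a regular configuration with connected flat model $Y$. Let $T(\sigma)$ be decorations depending continuously on a parameter $\sigma$ in a compact set $B\subset\rr^d$, each $T_p(\sigma)$ having constant cardinality. For all large $L$ and all $\sigma\in B$ there is a properly embedded $H$-surface $M_{L,\sigma}\subset\E$, marked by a homeomorphism with $Y$, such that:
\begin{enumerate}
\item $M_{L,\sigma}$ has finite total curvature and $|A|\le\sup_S|A|+1$. If $H=0$, its ends are asymptotic to pairwise disjoint embedded admissible polygons.
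\item $[M_{L,\sigma}]$ is continuous in $\sigma$, and $[M_{L_i,\sigma_i}]\to[Y_{T(\sigma)}]$ whenever $L_i\to\infty$ and $\sigma_i\to\sigma$.
\end{enumerate}
\end{theorem}

The rest of this section proves the theorem. All estimates are uniform in $\sigma$.

We first \emph{stack} the configuration. At heights $|t-Lt_j|\le\sqrt L$ we take the cylinders over the arcs not involved in the $j$-th flip, together with a fixed block over $\Omega_j$ translated vertically by $Lt_j$. We choose the block which goes down along the removed sides and up along the new ones. In the unit intervals of height above and below, we multiply the functions $v_\gamma$ of Lemma~\ref{lem:S} by a cutoff function of $t$. At the remaining heights we take the cylinders over the current matching. This gives a surface $\Sigma^0$. It is homeomorphic to $Y$, since each block is a disk joining four sheets in the same cyclic order as the corresponding cone point.

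For each vertex $p$ fix an arc $\gamma_p$ of the configuration with endpoint $p$, and let $x$ be an arclength on it, increasing towards $p$. All arcs at $p$ are asymptotic. By Lemma~\ref{lem:S}, over a neighborhood of $p$ the surface $\Sigma^0$ is a single normal graph over $C_{\gamma_p}$. The graph function tends to zero with all derivatives as $x\to+\infty$, uniformly in the height and in $L$.

If $T_p\ne\emptyset$, take a row with $|T_p|$ flips, placed so that its initial ray is $\gamma_p$ and its vertex $0$ is $p$. Stack it in the same way, with heights $LT_p$. Over a neighborhood of the other endpoint of $\gamma_p$ it is a single normal graph over $C_{\gamma_p}$, which tends to zero as $x\to-\infty$. Move it by the isometry of $\E$ acting on $C_{\gamma_p}$ as $(x,y)\mapsto(x+2\sqrt L,y)$. Extend $x$ to $\E$ so that it is constant on the normal geodesics of $C_{\gamma_p}$. We keep $\Sigma^0$ in $\{x\le\sqrt L\}$ and the moved row in $\{x\ge\sqrt L+1\}$. In between we interpolate the two graphs by a cutoff function of $x$. We call this \emph{splicing}.

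Doing this for every $p$ we get a surface $\Sigma=\Sigma_{L,\sigma}$. Each splicing replaces a half-plane by a topological half-plane, so $\Sigma$ is marked by a homeomorphism with $Y$. Let $N'$ be the total number of blocks, including those of the rows. In each block we fix a \emph{center} $o_j$, corresponding to one fixed point of $S$.

Distinct arcs or quadrilaterals present at the same height in a stack are at positive distance, and all the functions we have cut off tend to zero as $L\to\infty$. So Lemma~\ref{lem:S} gives:
\begin{itemize}
\item[(a)] $\Sigma$ is properly embedded. It has bounded geometry and an embedded tubular neighborhood of radius $\rho>0$, uniformly in $L$. Its mean curvature tends to $H$ uniformly, with all derivatives.
\item[(b)] Let $q_L\in\Sigma$ and $L\to\infty$. Up to isometries and subsequences, $(\Sigma,q_L)$ converges smoothly to a block if the intrinsic distance from $q_L$ to the centers stays bounded, and to a cylinder $C_\gamma$ if this distance tends to infinity.
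\item[(c)] Fix $L$. Over each compact subset of $\hh$, for large $|t|$, the surface $\Sigma$ is a union of vertical cylinders over arcs or spliced arcs. Over a neighborhood of each final vertex, it is a normal graph over some $C_\gamma$, and the graph function tends to zero at the vertex with all derivatives.
\end{itemize}

For each block let $W_j$ be a bending field at the vertex $p_j$. We take the support of its cutoff function so small that, in its own configuration or row, it misses the other supports and the closed $\rho$-neighborhoods of all arcs and quadrilaterals which do not have $p_j$ as a vertex. The fields of a row are moved along with it. For $s\in\rr^{N'}$ let $\Phi_s$ be the composition of the flows of the $W_j$ for times $s_j$, those of the rows being applied first. It is a diffeomorphism of $\E$ commuting with vertical translations.

For small $s_j$, the flow of $W_j$ is an isometry over a fixed neighborhood of $p_j$. For large $L$, the supports belonging to a row lie so close to the vertex $p$ that the flows of the original configuration act on them isometrically. Hence, in the $\rho$-neighborhood of $\Sigma$, the metric $\Phi_s^*ds^2$ differs from $ds^2$ only over $N'$ compact subsets of $\hh$. Over each of them it is, up to an isometry, a smooth family of $\xi$-invariant metrics independent of $L$.

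Let $H(u,s)$ be the mean curvature, for the metric $\Phi_s^*ds^2$, of the normal graph of a function $u$ over $\Sigma$. Using the usual unweighted H\"older spaces, define near the origin
\[
F:C^{2,\alpha}(\Sigma)\times\rr^{N'}\to C^{0,\alpha}(\Sigma)\times\rr^{N'},\qquad
F(u,s)=\big(2H(u,s)-2H,\ (u(o_j))_j\big).
\]
By (a) and the previous paragraph, $F$ has uniformly bounded second derivatives on a ball of fixed radius, and $F(0)\to0$ as $L\to\infty$. Its differential is
\[
DF(0)(u,s)=\Big(Ju+\sum_is_ih_i,\ (u(o_j))_j\Big),
\]
where the $h_i$ are uniformly bounded in $C^{0,\alpha}$.

\begin{claim}\label{cl:inv}
For large $L$, the operator $DF(0)$ is invertible, with uniformly bounded inverse.
\end{claim}

\begin{proof}
By (b), $V\le-c^2/2$ outside a compact subset of $\Sigma$. The operator $\Delta+\min(V,-c^2/2)$ is an isomorphism $C^{2,\alpha}\to C^{0,\alpha}$, by the maximum principle and the Schauder estimates. Since $J$ is a compact perturbation of it, $DF(0)$ is Fredholm of index zero. So it suffices to prove a uniform lower bound.

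If there is none, the Schauder estimates give a sequence $L\to\infty$ and pairs $(u_L,s_L)$ with $\sup|u_L|+|s_L|=1$, bounded in $C^{2,\alpha}\times\rr^{N'}$, such that $DF(0)(u_L,s_L)\to0$. We may assume $s_L\to s$. Passing to the limit around $o_j$, we get a function $u$ on the $j$-th block, bounded in $C^2$, with
\[
Ju+\sum_is_ih_i=0,\qquad u(o_j)=0.
\]
By Lemma~\ref{lem:decay}, $\nu$ and $\nabla\nu$ are integrable. Green's formula then gives $\int\nu Ju=0$, so
\[
\sum_is_i\int\nu h_i=0\qquad\text{on every block.}
\]
On a block of a row, the only nonzero limit $h_i$ is its own. On a block of the original configuration, $h_i$ vanishes unless $W_i$ belongs to the original configuration and $p_i$ is a vertex of $\Omega_j$. In that case $i=j$, or $i$ precedes $j$ in the order given by regularity. Thus the linear system is triangular, and its diagonal entries are nonzero by Lemma~\ref{lem:flux}. Hence $s=0$.

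Now Lemma~\ref{lem:S} and $u(o_j)=0$ give $u=0$ on every block. Since $\sup|u_L|\to1$, there are points $q_L$ with $|u_L(q_L)|\ge1/2$, and their distance to the centers tends to infinity. By (b) we obtain a nonzero bounded solution of $\Delta u=c^2u$ on the Euclidean plane, a contradiction.
\end{proof}

By the inverse function theorem, $F$ has a unique zero $(u,s)$ in a ball of fixed small radius, and this zero tends to $0$ as $L\to\infty$. Let $M=M_{L,\sigma}$ be the image by $\Phi_s$ of the graph of $u$. By (a) it is a properly embedded $H$-surface. Its metric is $(1+o(1))$-bi-Lipschitz to that of $\Sigma$. The bound on $A$ follows from (b), because the cylinders are themselves limits of $S$.

\begin{claim}\label{cl:ftc}
$M$ has finite total curvature. If $H=0$, its ends are asymptotic to pairwise disjoint embedded admissible polygons.
\end{claim}

\begin{proof}
Fix a large $L$. By Lemma~\ref{lem:decay} it suffices to show that $\nu\to0$ on $M$. Let $q_i$ be a divergent sequence in $\Sigma$. After passing to a subsequence there are two cases.

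Suppose that $\pi(q_i)$ is bounded. By (c), after vertical translations we obtain in the limit a complete vertical cylinder, and a function $u_\infty$ on it whose graph has mean curvature $H$ for $\Phi_s^*ds^2$. The function $u_\infty$ is small in $C^{2,\alpha}$. The difference of two small solutions of this equation satisfies a linear equation whose coefficients are close in $C^{0,\alpha}$ to those of $\Delta-c^2$. Such an operator is invertible, so the small solution is unique. Since the equation is invariant by vertical translations, so is $u_\infty$. As $\Phi_s$ commutes with these translations, the corresponding limit of $M$ is a vertical cylinder.

Suppose that $\pi(q_i)$ tends to a final vertex. There $\Phi_s$ is an isometry. By (c), after isometries we obtain a small $H$-graph over some $C_\gamma$ for the metric $ds^2$. By the same uniqueness it is $C_\gamma$ itself.

In both cases $\nu\to0$. If $H=0$, the limits in the first case are vertical geodesic planes. They join the images of the final vertices under the flows, according to two non-crossing matchings, one as $t\to-\infty$ and one as $t\to+\infty$. The limit points in the second case lie on the vertical lines over these images, which are distinct. This gives the stated polygons.
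\end{proof}

By Huber's theorem \cite{Hu}, $M$ is conformally a punctured compact surface, so $[M]$ is defined. The next claim completes the proof of Theorem~\ref{th:glue}.

\begin{claim}
Item 2 of Theorem~\ref{th:glue} holds.
\end{claim}

\begin{proof}
Fix $L$. As $\sigma'\to\sigma$, the surface $\Sigma_{L,\sigma'}$ is a normal graph over $\Sigma_{L,\sigma}$ which tends to zero uniformly with all derivatives, and $\Phi_s$ does not depend on $\sigma$. With this identification $F$ is continuous in $\sigma$, and so is its unique small zero. Hence the metrics of $M_{L,\sigma}$ vary continuously in the bi-Lipschitz sense, and $[M_{L,\sigma}]$ is continuous.

Now let $L=L_i\to\infty$ and $\sigma_i\to\sigma$. Away from its cone points, $Y_{T(\sigma)}$ is covered by two kinds of charts. The first are the open half-planes of the final vertices. The second are thin rectangles $(-\delta,\delta)\times I$ around segments of the lines $x=0$ whose closures contain no cone point. Both have counterparts in $\Sigma$.

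Towards a final vertex, at distance much larger than $\sqrt L$, the surface $\Sigma$ is a graph over a half-cylinder, and the graph function tends to zero with all derivatives. For a rectangle, consider the cylinder over the corresponding arc or spliced arc. On all these cylinders we use flat coordinates whose origin is at distance $O(\sqrt L)$ from the origin of $\E$. Then $y$ differs by $O(|x|+\sqrt L)$ from $t$, and also from the height functions of the moved rows. So, for small $\delta$, the region $|x|<\delta L$, $y\in LI$, of the cylinder avoids the heights at which that sheet was modified, and it is contained in $\Sigma$.

The transition maps between these pieces are normal projections between asymptotic cylinders. On the overlaps where $|x|$ is comparable to $L$, their differentials tend to the identity and they shift the coordinates by $o(L)$. After division by $L$ they converge in $C^1$ to the transition maps of $Y_{T(\sigma)}$. Hence there is an exhaustion of $Y_{T(\sigma)}$ minus its cone points by compact sets $K_i$, with $(1+o(1))$-quasiconformal embeddings $K_i\to M_{L_i,\sigma_i}$.

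We may take $K_i$ to be the complement of small disks around the cone points and punctures. It has the same genus as $M_{L_i,\sigma_i}$, so each complementary component of its image has genus zero and one boundary curve. Those corresponding to punctures are noncompact, and they account for all the ends. Thus they are once-punctured disks, and the others are disks.

It remains to fill in these disks. Let $D$ be a fixed coordinate disk around a cone point or puncture. The image of $\partial D$ bounds a disk in the compactification of $M_{L_i,\sigma_i}$. Uniformize it, sending to $0$ a point outside the image of $K_i$, namely the puncture if there is one. We get $(1+o(1))$-quasiconformal embeddings of annuli $\{r_i\le|z|\le1\}$, with $r_i\to0$, into $\{0<|z|\le1\}$, which preserve the unit circle. After reflection in the circle, they subconverge to rotations. Their boundary values therefore have quasisymmetry constants tending to $1$, and extend to $(1+o(1))$-quasiconformal maps of the disk fixing $0$. Using these extensions on the disks $D$, we obtain $(1+o(1))$-quasiconformal homeomorphisms $Y_{T(\sigma)}\to M_{L_i,\sigma_i}$ compatible with the markings.
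\end{proof}

\section{Topology and conformal type}

\begin{lemma}\label{lem:top}
For all $g\ge0$ and $k\ge1$ there is a regular configuration whose flat model is connected and has genus $g$ and $k$ ends.
\end{lemma}

\begin{proof}
Every arc is a side of a Scherk quadrilateral lying on its left, and of another lying on its right. So there are arcs $\gamma_0,\dots,\gamma_k$ and Scherk quadrilaterals $R_1,\dots,R_k$ such that $\gamma_{i-1},\gamma_i$ are opposite sides of $R_i$, and $R_i,R_{i+1}$ lie on opposite sides of $\gamma_i$. Start from the matching $\{\gamma_0,\dots,\gamma_k\}$. For $i=1,\dots,k$ in turn, flip $r_i$ times in $R_i$, where
\[
r_1=\dots=r_{k-1}=2,\qquad r_k=2g+1.
\]
The flat model is connected. Its ends correspond to $\gamma_0,\dots,\gamma_{k-2}$, each traversed twice, and to $\partial R_k$. Its Euler characteristic is $k+1-\sum r_i=2-2g-k$. So it has the required topology. We now make the configuration regular by separating the repeated quadrilaterals.

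Fix a small $\delta>0$. We define Scherk quadrilaterals $R_{i,l}$, $1\le l\le r_i$, close to $R_i$, and call $\gamma_{i,l}$ their side close to $\gamma_i$. Put $R_{1,1}=R_1$. Obtain $R_{i,l+1}$ from $R_{i,l}$ by the hyperbolic translation of length $\delta$ which preserves the side opposite to $\gamma_{i,l}$ and moves the endpoints of $\gamma_{i,l}$ counterclockwise. Obtain $R_{i+1,1}$ from $R_{i+1}$ by an isometry close to the identity taking $\gamma_i$ to $\gamma_{i,r_i}$. We start from $\{\gamma_0,\gamma_{1,1},\dots,\gamma_{k,1}\}$ and flip once in each $R_{i,l}$.

Between the flips in $R_{i,l}$ and $R_{i,l+1}$ we must move the two endpoints of $\gamma_{i,l}$ to those of $\gamma_{i,l+1}$. We move them one at a time. Suppose that $p$ must move to $p'$, and is currently joined to $q$. There is a Scherk quadrilateral with vertices $q,p,p^*,p'$, where $p^*$ lies in the short interval between $p$ and $p'$ and has the same type, source or sink, as $q$. We insert a flip in this quadrilateral. We add its short side between $p^*$ and $p'$ to all earlier matchings, and its short side between $p$ and $p^*$ to all later ones.

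For small $\delta$ the arcs of each matching are disjoint. Indeed, the long arcs converge as $\delta\to0$ to those of a matching of the first configuration. The short arcs shrink to the endpoints of the $\gamma_i$. After a Euclidean dilation by a factor of order $1/\delta$ at such an endpoint, the arcs near it converge to a matching of a row, whose arcs have disjoint closures.

Each inserted flip increases $n$ and $N$ by one, and inserts two sides in one of the closed curves of $\mu_0\cup\mu_N$. So the flat model keeps its topology. To see regularity, order the $R_{i,l}$ first, lexicographically, and the inserted quadrilaterals afterwards. As the new vertex, take an endpoint of $\gamma_{i,l}$ for $R_{i,l}$, and $p^*$ for an inserted quadrilateral.
\end{proof}

Let $X$ have genus $g$ and $k$ punctures, and fix the configuration of Lemma~\ref{lem:top}, with flat model $Y$. Let $d$ be the real dimension of the Teichm\"uller space. If $d=0$, Theorem~\ref{th:main} follows from Theorem~\ref{th:glue} with the empty decoration. So we assume $d>0$.

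Let $\Gamma\subset Y$ be the graph formed by the segments of the lines $x=0$ which join two cone points. Cutting $Y$ along $\Gamma$ gives $k$ \emph{faces}, each homeomorphic to $\mathbb S^1\times[0,\infty)$. The horizontal rays from the cone points divide a face into half-strips, one for each side of an edge, and sectors between consecutive half-strips. The angles of these sectors are multiples of $\pi$, possibly zero.

We identify $Y$ with $X$ by an orientation-preserving homeomorphism. After an isotopy we may assume the following.
\begin{itemize}
\item Away from its vertices, $\Gamma$ is smoothly embedded in $X$.
\item Near a vertex of valence $v$, it consists of $v$ equiangular radii in a holomorphic coordinate $z$, and the flat length from the vertex is $|z|^{v/2}$.
\item Some edge contains an open subarc $I_0$ which is nowhere real analytic.
\end{itemize}
Each face of $X$ is conformally the half-cylinder $Q=(\rr/\zz)\times[0,\infty)$. Let $\theta$ be the induced parameter on its boundary. By boundary regularity, and by Schwarz reflection in the variable $z^{v/2}$ at the corners, $\theta$ is a $C^1$ function of the flat length, with nonzero derivative, on each closed side of an edge.

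Let $U$ be a small disk which $I_0$ divides into two halves and which meets no other part of $\Gamma$. Call one half $U^+$. Given smooth vector fields $V_1,\dots,V_d$ supported in $U$ and tangent to $I_0$, let $\psi_\sigma$ be the time-one flow of $\sum\sigma_iV_i$. Let $X_\sigma$ be $X$ with its complex structure replaced, on $U^+$ only, by the pullback under $\psi_\sigma$.

\begin{lemma}\label{lem:chart}
The $V_i$ can be chosen so that $\sigma\mapsto[X_\sigma]$ is a local diffeomorphism at $0$.
\end{lemma}

\begin{proof}
A field $V$ gives the infinitesimal Beltrami coefficient $1_{U^+}\bar\partial V$. Parametrize $I_0$ by $\gamma$ and write $V=v\gamma'$ along it. By Stokes' theorem, the real part of its pairing with an integrable holomorphic quadratic differential $\phi$ is a nonzero constant times
\[
\int_{I_0}v\ {\rm Im}\,\phi(\gamma',\gamma').
\]
Suppose this vanishes for all $v$, and $\phi\ne0$. Then, away from the zeros of $\phi$, the arc $I_0\cap U$ is a horizontal or vertical trajectory of $\phi$, so it is real analytic. This is a contradiction. Hence these coefficients span the tangent space of the Teichm\"uller space over $\rr$.
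\end{proof}

We use $\sigma$ as a coordinate on the Teichm\"uller space, on a ball $|\sigma|<3r$, and we set $B=\{|\sigma|\le r\}$. The faces of $X_\sigma$ are uniformized by composing the previous uniformizations with $\psi_\sigma$ on $U^+$. Their boundary parameters $\theta_\sigma$ depend continuously on $\sigma$, are uniformly bi-Lipschitz functions of the flat length, and agree with $\theta$ near the vertices of $\Gamma$.

For a large integer $m$ we define a decoration $T^m(\sigma)$. Let $I$ be a side of an edge, lying in the half-plane $\Pi_p$. Its $\theta_\sigma$-length $\ell_I$ does not depend on $\sigma$. Divide $I$ into $\lceil m\ell_I\rceil$ intervals of equal $\theta_\sigma$-length, and put the heights of the interior division points in $T_p$. Where a sector has angle zero, its two half-strips lie in the same $\Pi_p$, and we also put the height of its apex in $T_p$. These sets depend continuously on $\sigma$ and have constant cardinality.

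\begin{lemma}\label{lem:approx}
$[Y_{T^m(\sigma)}]\to[X_\sigma]$ as $m\to\infty$, uniformly for $\sigma\in B$.
\end{lemma}

\begin{proof}
Let $P$ be the flat annulus obtained by gluing the half-strip $[0,1]\times[0,\infty)$ and a sector of angle $2\pi$ along their infinite sides. Its end is conformally a punctured disk, on which the flat metric is $|\omega|$ for a holomorphic form $\omega$ with a double pole. Fix a quasiconformal homeomorphism $P\to Q$ which is the identity on the boundary $\rr/\zz$ and is conformal outside a compact set. At flat distance $\varrho$ from the boundary it scales lengths by $O(1/\varrho)$. So the image of the half-strip has finite area in $Q$.

A face of $Y_{T^m(\sigma)}$ is a cyclic union of $m'=m+O(1)$ half-strips and $m'$ sectors. The widths of the half-strips are comparable to $1/m$. The angles of the sectors are bounded positive multiples of $\pi$, and all but boundedly many equal $2\pi$. Dilate the face by $m$. Then map it to the $m'$-fold cover of $P$, stretching linearly the width of each half-strip and the angle of each sector. Compose with the lift of $P\to Q$ and with the dilation by $1/m'$. We get a homeomorphism from the face onto $Q$, with dilatation bounded independently of $m$ and $\sigma$.

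Its inverse is conformal outside a set which has area $O(1/m)$ in each compact part of $Q$. Indeed, the half-strips and the non-conformal parts of the lifted map cover an area $O(m'/m'^2)$. The image of each exceptional sector is one of $m'$ rotated copies of a region, with disjoint interiors.

On the boundary this map is a parameter $\theta^m$ which increases by $1/m'$ on each interval of the division, linearly in the flat length. After a rotation, $\varphi=\theta_\sigma\circ(\theta^m)^{-1}$ is uniformly bi-Lipschitz and differs from the identity by $O(1/m)$. We compose with the map of $Q$ given by
\[
(\theta,y)\mapsto\big((1-my)\varphi(\theta)+my\,\theta,\ y\big)\quad\text{for }y\le1/m,
\]
and by the identity for $y\ge1/m$. This map is uniformly bi-Lipschitz, and the boundary parameter is now $\theta_\sigma$.

Identifying $Q$ with the corresponding face of $X_\sigma$, the maps of all the faces agree along $\Gamma$. They define uniformly quasiconformal homeomorphisms $X_\sigma\to Y_{T^m(\sigma)}$, compatible with the markings, whose Beltrami coefficients tend to zero in measure, uniformly in $\sigma$. The lemma follows from the continuous dependence of solutions of the Beltrami equation under almost everywhere convergence of coefficients bounded by a constant less than one \cite{AB}.
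\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lem:approx}, fix $m$ so that the coordinate of $[Y_{T^m(\sigma)}]$ is within $r/2$ of $\sigma$ for all $\sigma\in B$. Apply Theorem~\ref{th:glue} to the decorations $T^m(\sigma)$. By item 2 and the compactness of $B$, for large $L$ the coordinate $G(\sigma)$ of $[M_{L,\sigma}]$ is a continuous function on $B$ with $|G(\sigma)-\sigma|\le r$. By Brouwer's theorem the map $\sigma\mapsto\sigma-G(\sigma)$ of $B$ has a fixed point $\sigma_0$. Then $G(\sigma_0)=0$, so $M_{L,\sigma_0}$ is conformally equivalent to $X$. The remaining properties are item 1 of Theorem~\ref{th:glue}.
\end{proof}

\end{document}
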